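\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\title{Expander codes and largeness of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\begin{abstract}
We show that linear growth of first Betti numbers in a tower of finite covers does not force a finitely presented group to be large, and that the obstruction is precisely property ($\tau$). An infinite, finitely presented, residually finite group $Q$ has property ($\tau$) if and only if it is a quotient of a finitely presented, residually finite group which is not large, and in which the preimage of each index $n$ subgroup of $Q$ has first Betti number at least $n$. This answers a question of Button. We give applications to nilpotent covers, to $L^2$--Betti numbers and to combinatorial group theory.
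\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $G$ be a finitely presented group. We call $G$ {\bf large} if one of its finite index subgroups surjects onto the free group $F_2$. A {\bf tower} in $G$ is a strictly decreasing sequence $\{G_n\}$ of finite index normal subgroups. It is {\bf exhausting} if $\bigcap G_n=1$, and it has {\bf linear growth} if \[\limsup_{n\to\infty}\frac{b_1(G_n)}{[G:G_n]}>0.\] Koberda \cite{Ko} showed that $G$ is large exactly when $b_1$ is unbounded over the finite abelian covers of some finite cover of a presentation complex. It is natural to expect that the restriction to abelian covers can be dropped if the Betti numbers grow quickly enough, and Button asked whether linear growth suffices \cite[Question 14]{Bu}. Our principal result determines the deck groups for which it does:

\begin{thm}\label{t:main}
Let $Q$ be an infinite, finitely presented, residually finite group. Then the following are equivalent:
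\begin{enumerate}
\item
$Q$ has property ($\tau$).
\item
There is a finitely presented, residually finite group $G$ which is not large, and a surjection $\phi:G\to Q$, such that \[b_1(\phi^{-1}(H))\geq [Q:H]\] for every finite index subgroup $H<Q$.
\item
There is a finitely presented group $G$ which is not large, a surjection $\phi:G\to Q$, and an exhausting tower $\{Q_n\}$ in $Q$ such that $\{\phi^{-1}(Q_n)\}$ has linear growth.
\end{enumerate}
In (2), one may replace ``residually finite'' by ``torsion--free hyperbolic''.
\end{thm}

We recall property ($\tau$) in Section \ref{s:back}. It holds for every Kazhdan group, and for some groups without property (T), such as $\SL_2(\bZ[1/p])$. Taking $Q$ to be a congruence subgroup of $\SL_3(\bZ)$ gives a negative answer to Button's question. It also shows that Koberda's theorem fails for nilpotent covers, even when the growth is linear:

\begin{cor}\label{c:nilp}
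For each prime $p$ there is a finitely presented, residually finite group $G$ which is not large, and a tower $\{G_n\}$ in $G$, such that $G/G_n$ is a $p$--group and $b_1(G_n)\geq [G:G_n]$ for all $n$.
\end{cor}

The tower in Corollary \ref{c:nilp} cannot be exhausting:

\begin{cor}\label{c:l2}
A finitely presented group which has an exhausting tower with linear growth is large. Equivalently, every finitely presented, residually finite group with positive first $L^2$--Betti number is large.
\end{cor}

If $G$ has $d$ generators, then Schreier's formula gives $b_1(H)\leq (d-1)[G:H]+1$ for each finite index subgroup $H$, with equality when $G$ is free of rank $d$. We show that the growth rate of the free group is the only one which forces largeness:

\begin{thm}\label{t:sharp}
Let $d\geq 2$.
\begin{enumerate}
\item
For every $\eps>0$ there is a $d$--generator, finitely presented group $G$ which is not large, and a tower $\{G_n\}$ in $G$, such that $b_1(G_n)\geq (d-1-\eps)[G:G_n]$ for all $n$.
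\item
If a $d$--generator, finitely presented group $G$ is not large, then there is an $\eps>0$ such that $b_1(H)\leq(d-1-\eps)[G:H]+2$ for every finite index subgroup $H<G$.
\end{enumerate}
\end{thm}

\subsection{Notes and references}
The closest earlier work is that of Lackenby \cite{La1,La3,La4}. He proved in \cite[Theorem 1.1]{La3} that if a finitely presented group has linear growth of mod $p$ homology along a subnormal series with $p$--power indices, then either the group is large or it has property ($\tau$) with respect to the series. He asked there whether the first alternative always holds. Our examples show that it does not, even when rational homology is used. He also showed that any counterexample gives rise to a family of asymptotically good error--correcting codes. We go in the opposite direction, and build the groups from codes.

The implication (3) $\Rightarrow$ (1) of Theorem \ref{t:main} is the easier one. Its proof follows Lackenby's method of cutting a cover along a small set of edges, with a trace computation in place of his hypothesis on the indices. Corollary \ref{c:l2} was proved for virtually residually $p$ groups in \cite[Theorem 1.6]{La4}, and the general case may be known to experts. The main contribution of this article is the implication (1) $\Rightarrow$ (2), together with the first part of Theorem \ref{t:sharp}.

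A weaker question than Question 14, also raised in \cite{Bu}, is whether virtually infinite first Betti number implies largeness for finitely presented groups; see also Bridson and Kochloukova \cite{BK}. For groups which are only finitely generated, the wreath product $\bZ\wr\bZ$ is a counterexample to both statements. The difficulty lies in finite presentability.

Our groups are modeled on the expander codes of Tanner \cite{Ta} and Sipser--Spielman \cite{SS}. We place generators on the edges of a graph and impose the parity checks of a Reed--Solomon code at each vertex, working over a cyclotomic ring so that the code has large distance modulo every prime. We then require only nearby generators to commute. Similar presentations occur as the solution groups of \cite{CLS}. Counting parity checks gives the lower bound on Betti numbers. The Sipser--Spielman distance estimate turns out to need only local commutativity, and it yields a fixed point theorem in the spirit of Garland \cite{Ga} and \.Zuk \cite{Zu}. To pass from fixed points to the failure of largeness, we use an idea of Lackenby \cite{La2} and Olshanskii--Osin \cite{OO}.

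To make the examples residually finite we prove a Rips construction whose kernel has property (T) and whose middle term is finitely presented and residually finite (Theorem \ref{t:rips}). Wise \cite{Wi} obtained residual finiteness, and Ollivier--Wise \cite{OW} and Belegradek--Osin \cite{BO} obtained property (T), in separate constructions. Theorem \ref{t:rips} relies on the computer--assisted spectral estimate of Kaluba, Kielak and Nowak \cite{KKN}, and it is used only for the assertions that our examples are residually finite. We do not know whether the groups in the first part of Theorem \ref{t:sharp} can be chosen residually finite.

\section{Background}\label{s:back}
\subsection{Property ($\tau$) and approximation}
If $U$ is a set of vertices in a finite graph, we write $\partial U$ for the set of edges joining $U$ to its complement. The {\bf Cheeger constant} $h$ of the graph is the minimum of $|\partial U|/|U|$ over nonempty sets $U$ containing at most half of the vertices. Taking preimages shows that $h$ does not increase on passing to a finite cover.

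A group $Q$ with a finite generating set has {\bf property ($\tau$)} if the Cayley graphs of its nontrivial finite quotients have Cheeger constants bounded away from zero. This does not depend on the generating set. It follows from property (T), and it implies that every finite index subgroup of $Q$ has finite abelianization (see \cite[Chapter 4]{Lu}). We will use it in the following form.

\begin{lemma}\label{l:gap}
Let $Q$ be an infinite group with property ($\tau$), and let $\lambda>0$. There are arbitrarily long lists $s_1,\ldots,s_\Delta$ of elements of $Q$ such that for every finite quotient $\Phi$ of $Q$, the operator \[(Mf)(g)=\frac{1}{\Delta}\sum_{j=1}^\Delta f(gs_j)\] has norm at most $\lambda$ on the functions $f\in\ell^2(\Phi)$ with sum zero.
\end{lemma}
\begin{proof}
Let $S$ be a finite symmetric generating set containing the identity. The averaging operator of $S$ is self--adjoint, and its spectrum is bounded below by $-1+2/|S|$. On functions with sum zero, the discrete Cheeger inequality bounds its spectrum above by a constant less than one which does not depend on $\Phi$. We list all $|S|^m$ products of $m$ elements of $S$, with repetitions, for $m$ large.
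\end{proof}

We also need L\"uck's approximation theorem:

\begin{thm}[See \cite{Lueck}, Theorem 13.3]\label{t:luck}
Let $\phi:G\to Q$ be a surjection, with $G$ finitely presented, and let $\{Q_n\}$ be an exhausting tower in $Q$. Then the limit of $b_1(\phi^{-1}(Q_n))/[Q:Q_n]$ exists and does not depend on the tower. When $\phi$ is the identity, it is the first $L^2$--Betti number of $G$.
\end{thm}

\subsection{Two tests for largeness}
The first test is standard (cf. \cite[Section 3]{La3}), and gives a sufficient condition.

\begin{lemma}\label{l:two}
Let $Y$ be a finite connected $2$--complex, and let $\alpha,\beta$ be integral cellular $1$--cocycles whose classes are linearly independent in $H^1(Y,\bR)$. Suppose that no $2$--cell has an edge from each of the two supports on its boundary. Then $\pi_1(Y)$ surjects onto $F_2$.
\end{lemma}
\begin{proof}
Orient the edges, and label the edge $e$ by $x^{\alpha(e)}y^{\beta(e)}\in F_2=\langle x,y\rangle$. The label of the boundary of each $2$--cell is trivial, so we get a homomorphism $\pi_1(Y)\to F_2$. Its image projects to a rank two subgroup of $\bZ^2$, and is therefore a nonabelian free group.
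\end{proof}

The second test gives a necessary condition. The counting argument is the one used to show that a large group stays large when suitable high powers are killed \cite{La2,OO}. By a {\bf Euclidean action} we will mean an action by affine isometries on a finite dimensional Euclidean space, whose linear part has finite image.

\begin{lemma}\label{l:action}
Let $G$ be a finitely generated large group, and let $B_1,\ldots,B_m$ be abelian subgroups. Then $G$ has a Euclidean action in which each $B_i$ has a fixed point but $G$ does not.
\end{lemma}
\begin{proof}
Choose a finite index normal subgroup $H_0<G$ and a surjection $\pi:H_0\to F$ onto a nonabelian free group. The groups $H_0\cap gB_ig^{-1}$, for $g\in G$, lie in finitely many $H_0$--conjugacy classes, and their images in $F$ are cyclic. So there are nontrivial elements $w_1,\ldots,w_t\in F$ such that each image is trivial or conjugate to some $\langle w_j\rangle$.

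Since $F$ is residually finite, it has a normal subgroup $F'$ of some finite index $n$ such that the order $o_j$ of each $w_j$ in $F/F'$ is at least $t$. The $F$--conjugates of $w_j^{o_j}$ lie in at most $n/o_j$ conjugacy classes of $F'$. As $j$ varies, they therefore span a subspace of $H_1(F',\bR)$ of dimension at most $n$, whereas $b_1(F')\geq n+1$. Setting $H=\pi^{-1}(F')$, we obtain a nonzero homomorphism $\alpha:H\to\bR$ which vanishes on every $H\cap gB_ig^{-1}$.

Let $V$ be the set of functions $f:G\to\bR$ which satisfy $f(xh)=f(x)+\alpha(h)$ for all $x\in G$ and $h\in H$. This is an affine space modeled on $\ell^2(G/H)$, and left translation is a Euclidean action of $G$ on $V$. There is no fixed point, since $V$ contains no constant function. On the other hand, choose a representative $x$ for each double coset $B_ixH$, and set $f(bxh)=\alpha(h)$ for $b\in B_i$ and $h\in H$. This is well--defined because $\alpha$ vanishes on $H\cap x^{-1}B_ix$, and $f$ is a point of $V$ fixed by $B_i$.
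\end{proof}

\subsection{Cyclotomic units}\label{s:units}
Let $\ell_1,\ell_2$ be distinct primes and let $\zeta$ be a primitive root of unity of order $\ell_1\ell_2$. Then $1-\zeta$ is a unit of $\bZ[\zeta]$ (see \cite[Proposition 2.8]{Wa}). Hence $\zeta^i-\zeta^j$ is a unit whenever $i-j$ is prime to $\ell_1\ell_2$. A Vandermonde matrix whose nodes have unit differences is invertible over $\bZ[\zeta]$.

\section{Covers without expansion}
In this section we bound the Betti numbers of a group which is not large. Let $X$ be the complex of a finite presentation with $d$ generators, and let $L$ be the sum of the lengths of the relators. A connected cover $Y\to X$ of degree $n$ has $n$ vertices and $dn$ oriented edges. Each edge lies on at most $L$ two--cells, and each $2$--cell has at most $L$ edges. The space $Z$ of real $1$--cocycles on $Y$ has dimension $b_1(Y)+n-1$. We write $h(Y)$ for the Cheeger constant of the $1$--skeleton.

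\begin{lemma}\label{l:cheeger}
Suppose that $\pi_1(X)$ is not large, and let $Y\to X$ be a regular cover of degree $n\geq 2$. Then \[b_1(Y)\leq 1+(L^2+2)\,h(Y)\,n.\]
\end{lemma}
\begin{proof}
Suppose otherwise. Choose a set of vertices $U_0$ which realizes $h(Y)$, and let $U_1$ be its complement. Call a $2$--cell {\bf mixed} if it has vertices in both $U_0$ and $U_1$. Let $D$ consist of $\partial U_0$ and all edges of mixed cells. Each mixed cell has an edge in $\partial U_0$, so $|D|\leq(L^2+1)|\partial U_0|$.

Let $E_i$ be the set of edges with initial vertex in $U_i$, and let $\Pi$ be the orthogonal projection from the space of $1$--cochains onto $Z$. The diagonal entries of $\Pi$ are constant on orbits of the deck group, and $E_i$ contains exactly $|U_i|$ of the $n$ edges in each orbit. So the compression of $\Pi$ to $\bR^{E_i}$ has trace $|U_i|\dim Z/n$. Its eigenvalues lie in $[0,1]$, and hence its rank is at least its trace. It follows that the image of the restriction map $Z\to\bR^{E_i}$ has dimension at least $|U_i|\dim Z/n$.

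Take an element of this image which vanishes on $D\cap E_i$, and extend it by zero. The result is a cocycle. Indeed, it agrees with a cocycle on each $2$--cell whose vertices all lie in $U_i$, and it vanishes on the edges of every other $2$--cell. Thus the space $Z_i$ of cocycles supported on $E_i\setminus D$ satisfies \[\dim Z_i\geq \frac{|U_i|}{n}(b_1(Y)+n-1)-|D|.\]

Each edge of $E_i\setminus D$ has both ends in $U_i$, so a coboundary $df\in Z_i$ is determined by the restriction of $f$ to $U_i$. The image of $Z_i$ in $H^1(Y,\bR)$ therefore has dimension at least \[\frac{|U_i|}{n}(b_1(Y)-1)-|D|>(L^2+2)\,h(Y)\,|U_0|-(L^2+1)|\partial U_0|=|\partial U_0|\geq 1.\] The spaces $Z_i$ are defined over $\mathbb{Q}$, so we can choose integral cocycles $\alpha\in Z_0$ and $\beta\in Z_1$ with independent classes. A $2$--cell containing an edge from each support would be mixed, which is impossible since both supports avoid $D$. Lemma \ref{l:two} now shows that $\pi_1(X)$ is large, a contradiction.
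\end{proof}

\begin{prop}\label{p:notau}
Let $\phi:G\to Q$ be a surjection, with $G$ finitely presented, and let $\{Q_n\}$ be an exhausting tower in $Q$ such that $\{\phi^{-1}(Q_n)\}$ has linear growth. If $Q$ does not have property ($\tau$), then $G$ is large.
\end{prop}
\begin{proof}
Fix a finite presentation of $G$, and generate $Q$ by the images of its generators. There are finite index normal subgroups $R_n<Q$ such that the Cheeger constants of the groups $Q/R_n$ tend to zero. After passing to a subsequence, the groups $Q_n'=Q_n\cap R_1\cap\cdots\cap R_n$ form an exhausting tower. Let $Y_n$ be the cover corresponding to $\phi^{-1}(Q_n')$. Then $h(Y_n)\to 0$, while $b_1(Y_n)/[Q:Q_n']$ has a positive limit by Theorem \ref{t:luck}. The inequality of Lemma \ref{l:cheeger} fails for large $n$, so $G$ is large.
\end{proof}

\section{Expander codes and largeness}\label{s:code}
Throughout this section, $Q$ is an infinite, finitely presented group with property ($\tau$), and $0<\delta<1$.

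\subsection{The construction}
Apply Lemma \ref{l:gap} with $\lambda=\delta/4$ to get a list $s_1,\ldots,s_\Delta$ with $\Delta\geq 4/\delta$. Then there is an integer $r$ with
\begin{equation}\label{e:r}
\lambda\Delta<r\leq\delta\Delta/2.
\end{equation}
Let $\omega$ be a primitive root of unity whose order is a product of two distinct primes greater than $\Delta$, and write $\cO=\bZ[\omega]$. By Section \ref{s:units}, the differences between $\omega,\omega^2,\ldots,\omega^\Delta$ are units of $\cO$. Having made these choices, let $A$ be any nonzero $\cO$--module which is a free abelian group of finite rank $\rk A$.

Let $\Sigma$ be the bipartite graph with vertex set $Q\times\{0,1\}$ and edge set $Q\times\{1,\ldots,\Delta\}$, in which the edge $(q,j)$ joins $(q,0)$ to $(qs_j,1)$. Multiple edges are allowed. Each vertex $v$ meets exactly one edge with second coordinate $j$, which we denote by $e_j(v)$. The group $Q$ acts freely on $\Sigma$ by left multiplication, and $qe_j(v)=e_j(qv)$.

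We define a group $N$. It has a generator $a_e$ for each $a\in A$ and each edge $e$, and the following relations, where $a,b$ range over $A$:
\begin{enumerate}
\item[(R1)]
$a_eb_e=(a+b)_e$ for each edge $e$.
\item[(R2)]
$[a_e,b_f]=1$ whenever some edge of $\Sigma$ shares a vertex with $e$ and shares a vertex with $f$.
\item[(R3)]
$\prod_{j=1}^\Delta(\omega^{ij}a)_{e_j(v)}=1$ for each vertex $v$ and each $0\leq i<r$.
\end{enumerate}
The action of $Q$ on the edges preserves these relations, and we set \[G=N\rtimes Q.\] It is enough to use the generators $a_e$ and the relations (R2) and (R3) for $a,b$ in a basis of $A$, with (R1) serving to define the remaining generators. Since $\Sigma$ is locally finite and $Q\backslash\Sigma$ is finite, there are then finitely many $Q$--orbits of generators and of relations. Hence $G$ is finitely presented.

Write $A_e=\{a_e\mid a\in A\}<N$, and let $A_v$ be the group generated by the $A_e$ with $e$ incident to $v$. If $v$ and $w$ are adjacent, then $\langle A_v,A_w\rangle$ is abelian by (R2).

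\begin{lemma}\label{l:betti}
For every finite index subgroup $H<Q$, we have \[b_1(N\rtimes H)\geq(1-\delta)\,\Delta\,(\rk A)\,[Q:H].\]
\end{lemma}
\begin{proof}
Let $n=[Q:H]$. The graph $H\backslash\Sigma$ has $\Delta n$ edges and $2n$ vertices. Take the direct sum of one copy of $A$ for each of its edges, and impose the relations (R3) at each of its vertices. The result is the cokernel of a homomorphism $A^{2rn}\to A^{\Delta n}$, so it has rank at least $(\Delta-2r)n\rk A$. The group $N\rtimes H$ surjects onto it, by sending $H$ to zero and $a_e$ to the element $a$ in the summand indexed by $He$. Now apply \eqref{e:r}.
\end{proof}

\subsection{A fixed point theorem}
The next lemma says that the code at each vertex has large distance, for coefficients in any abelian group.

\begin{lemma}\label{l:distance}
Every nontrivial character of $A_v$ is nontrivial on more than $r$ of the subgroups $A_{e_1(v)},\ldots,A_{e_\Delta(v)}$.
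\end{lemma}
\begin{proof}
Let $J\subset\{1,\ldots,\Delta\}$ have $r$ elements. It suffices to show that the groups $A_{e_j(v)}$ with $j\notin J$ generate $A_v$. The matrix $(\omega^{ij})$, where $0\leq i<r$ and $j\in J$, is a Vandermonde matrix and is invertible over $\cO$. Given $j_0\in J$ and $a\in A$, we can thus find $a^{(0)},\ldots,a^{(r-1)}\in A$ such that $\sum_i\omega^{ij}a^{(i)}$ equals $a$ for $j=j_0$ and vanishes for all other $j\in J$. Multiplying together the relations (R3) for the pairs $(i,a^{(i)})$ expresses $a_{e_{j_0}(v)}$ in terms of the groups $A_{e_j(v)}$ with $j\notin J$.
\end{proof}

\begin{lemma}\label{l:fixed}
Suppose that $G$ has a Euclidean action on $V$ in which each $A_e$ has a fixed point. Then $G$ has a fixed point.
\end{lemma}
\begin{proof}
Since the linear part is finite, a subgroup of $G$ has a fixed point if and only if it acts through a finite group. If $v$ and $w$ are adjacent, then $\langle A_v,A_w\rangle$ is abelian and is generated by finitely many groups $A_e$. It therefore has a fixed point. In particular, each $\Fix(A_v)$ is a nonempty affine subspace.

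Let $Q_0$ be the kernel of the linear part of the action of $Q$. It acts by translations. It also has finite abelianization, by property ($\tau$), and so it acts trivially. Thus the subspaces $\Fix(A_v)$ and $\Fix(A_e)$ depend only on the images of $v$ and $e$ in the finite graph $\ol\Sigma=Q_0\backslash\Sigma$. This graph has vertex set $\Phi\times\{0,1\}$, where $\Phi=Q/Q_0$. Sums over $v$ and $e$ below are taken over the vertices and edges of $\ol\Sigma$.

Choose a point $o\in V$ which minimizes the nonnegative quadratic function $\sum_v\dist(o,\Fix(A_v))^2$. If $x$ is a vertex or an edge, let $u(x)$ be the vector pointing to $o$ from the nearest point of $\Fix(A_x)$. The vanishing of the gradient at $o$ says that
\begin{equation}\label{e:mean}
\sum_v u(v)=0.
\end{equation}
Let $\Pi_x$ be the orthogonal projection onto the orthogonal complement of the vectors fixed by the linear part of $A_x$. For any $z\in\Fix(A_x)$, we have $u(x)=\Pi_x(o-z)$.

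We make two local estimates, working in $\Sigma$. First let $e$ be an edge with endpoints $v$ and $w$, and let $z$ be fixed by $\langle A_v,A_w\rangle$. Decompose the complexified linear representation of this abelian group into eigenspaces. For $x\in\{v,w,e\}$, the map $\Pi_x$ projects onto the sum of those eigenspaces whose characters are nontrivial on $A_x$. A character which is nontrivial on $A_e$ is nontrivial on both $A_v$ and $A_w$. Hence
\begin{equation}\label{e:edge}
\langle u(v),u(w)\rangle=\langle\Pi_v\Pi_w(o-z),o-z\rangle\geq\langle\Pi_e(o-z),o-z\rangle=\|u(e)\|^2.
\end{equation}
Next let $v$ be a vertex. Decomposing into eigenspaces for $A_v$ and using Lemma \ref{l:distance}, we get $\sum_j\Pi_{e_j(v)}\geq r\,\Pi_v$. Evaluating on $o-z$ with $z\in\Fix(A_v)$ gives
\begin{equation}\label{e:vertex}
\sum_{j=1}^\Delta\|u(e_j(v))\|^2\geq r\,\|u(v)\|^2.
\end{equation}

Now regard $u$ as a pair of vector valued functions $u_0,u_1$ on $\Phi$, by setting $u_i(g)=u(g,i)$. Sum \eqref{e:edge} over all edges, and use \eqref{e:vertex} together with the fact that each edge has two endpoints. We obtain \[\Delta\,\langle u_0,Mu_1\rangle\geq\sum_e\|u(e)\|^2\geq\frac{r}{2}\big(\|u_0\|^2+\|u_1\|^2\big),\] where $M$ is the operator of Lemma \ref{l:gap}. On the other hand, write $u_i=m_i+u_i'$, where $m_i$ is constant and $u_i'$ has sum zero. By \eqref{e:mean} we have $m_1=-m_0$, so that \[\langle u_0,Mu_1\rangle=-\|m_0\|^2+\langle u_0',Mu_1'\rangle\leq\frac{\lambda}{2}\big(\|u_0\|^2+\|u_1\|^2\big).\] Since $r>\lambda\Delta$, these inequalities force $u_0=u_1=0$. So $o$ is fixed by every $A_v$, and hence by $N$.

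The affine subspace $\Fix(N)$ is invariant under $Q$, which acts through the finite group $\Phi$. The barycenter of the $Q$--orbit of $o$ is therefore fixed by $G$.
\end{proof}

\begin{prop}\label{p:notlarge}
The group $G=N\rtimes Q$ is not large.
\end{prop}
\begin{proof}
Suppose that $G$ is large, and apply Lemma \ref{l:action} to the abelian subgroups $A_{(1,1)},\ldots,A_{(1,\Delta)}$. Every $A_e$ is conjugate to one of these, so the resulting action contradicts Lemma \ref{l:fixed}.
\end{proof}

\section{Residually finite examples}
In this section we prove the following result, and then assemble the proof of Theorem \ref{t:main}.

\begin{thm}\label{t:rips}
For every finitely presented group $G$, there is a finitely presented, residually finite group $\widetilde G$ and a surjection $\widetilde G\to G$ whose kernel has property (T).
\end{thm}

\subsection{Automorphisms which fix a free factor}
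Let $K$ be a finitely generated group, let $F_n$ be free on $x_1,\ldots,x_n$, and write $P=K*F_n$. We let $\Aut(F_n)$ and $\Aut(K)$ act on $P$ by fixing the other factor. For $k\in K$, let $\rho_{i,k}$ be the automorphism which sends $x_i$ to $x_ik$ and fixes $K$ and the other $x_j$. The map $k\mapsto\rho_{i,k}$ is a homomorphism, and $\rho_{i,k}$ commutes with $\rho_{j,k'}$ for $i\neq j$. Let $E_n<\Aut(P)$ be generated by $\Aut(F_n)$ and all the $\rho_{i,k}$.

Write $\Lambda=\SAut(F_n)$ for the index two subgroup of $\Aut(F_n)$ generated by the Nielsen transvections $x_p\mapsto x_px_q^{\pm1}$ and $x_p\mapsto x_q^{\pm1}x_p$. Kaluba, Kielak and Nowak showed that the Laplacian of this generating set has a spectral gap which grows at least linearly in $n$. There are fewer than $4n^2$ transvections, so their result gives:

\begin{thm}[\cite{KKN}]\label{t:kkn}
There is a constant $c>0$ with the following property for all sufficiently large $n$. For every vector $w$ in a unitary representation $V$ of $\Lambda$, some Nielsen transvection $g$ satisfies \[\|gw-w\|\geq c\,n^{-1/2}\dist(w,V^\Lambda).\]
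\end{thm}

\begin{lemma}\label{l:T}
For $n$ sufficiently large, $E_n$ has property (T).
\end{lemma}
\begin{proof}
For a nonempty set $S\subset\{1,\ldots,n\}$, write $\rho_{S,k}=\prod_{i\in S}\rho_{i,k}$. We first observe that $\rho_{S,k}$ is conjugate to $\rho_{1,k}$ by an element of $\Lambda$. Indeed, fix $j\in S$ and replace $x_i$ by $x_ix_j^{-1}$ for each $i\in S\setminus\{j\}$. The automorphism $\rho_{S,k}$ multiplies $x_j$ by $k$ and fixes the rest of the new basis, so it is $\Lambda$--conjugate to $\rho_{j,k}$. An even permutation of the basis conjugates $\rho_{j,k}$ to $\rho_{1,k}$.

In particular, the group $E_n^+$ generated by $\Lambda$ and the $\rho_{1,k}$ contains every $\rho_{i,k}$. It is normalized by the inversion of $x_n$, and so has index at most two in $E_n$. It suffices to prove that $E_n^+$ has property (T).

Let $T$ be a generating set of $K$ with $t$ elements, and let $V$ be a unitary representation of $E_n^+$. Define operators \[X_{i,k}=1-\rho_{i,k},\qquad D_i=\sum_{k\in T}X_{i,k}^*X_{i,k},\qquad D=\frac1n\sum_{i=1}^nD_i,\] and let $\Theta$ be the compression of $D$ to $V^\Lambda$. This is a positive operator whose kernel consists of the $E_n^+$--invariant vectors. We claim that $\Theta^2\geq\Theta/8$ for large $n$.

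Let $v\in V^\Lambda$. By the first paragraph, $\langle\rho_{S,k}v,v\rangle$ does not depend on the nonempty set $S$. So $a_k=\|X_{i,k}v\|$ does not depend on $i$, and \[a^2:=\sum_{k\in T}a_k^2=\langle D_iv,v\rangle=\langle\Theta v,v\rangle.\] For distinct indices $i,j,l$, expanding the product gives \[\langle X_{l,k}X_{i,k}X_{j,k}v,v\rangle=\|v\|^2+(-3+3-1)\langle\rho_{1,k}v,v\rangle,\] and the real part of the right hand side is $a_k^2/2$. Since $\|X_{l,k}^*v\|=a_k$, the Cauchy--Schwarz inequality gives $\|X_{i,k}X_{j,k}v\|\geq a_k/2$. For $i\neq j$, commutativity now yields \[\langle D_iv,D_jv\rangle=\sum_{k,k'\in T}\|X_{i,k}X_{j,k'}v\|^2\geq\frac{a^2}{4},\qquad\text{and hence}\qquad\|Dv\|^2\geq\frac{n-1}{4n}\,a^2.\]

Next, $Dv$ is close to $V^\Lambda$. A Nielsen transvection $g$ involves two indices, and it commutes with $D_i$ for each of the other $n-2$ values of $i$. It therefore fixes those vectors $D_iv$. For every $i$ we have $\|D_iv\|^2\leq\|D_i\|\,a^2\leq 4ta^2$, so $\|gDv-Dv\|\leq 8\sqrt t\,a/n$. Theorem \ref{t:kkn} gives \[\|\Theta v\|^2=\|Dv\|^2-\dist(Dv,V^\Lambda)^2\geq\Big(\frac{n-1}{4n}-\frac{64t}{c^2n}\Big)a^2.\] For large $n$ this is at least $a^2/8$, which proves the claim.

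The spectrum of $\Theta$ thus lies in $\{0\}\cup[1/8,\infty)$. If $V$ has almost invariant vectors, then by Theorem \ref{t:kkn} it has almost invariant vectors lying in $V^\Lambda$. So $\langle\Theta v,v\rangle<1/8$ for some unit vector $v\in V^\Lambda$, and $\Theta$ has a nonzero kernel.
\end{proof}

\subsection{The Rips construction}
We will use the following known results.
\begin{enumerate}
\item[(a)]
Every finitely presented group is the quotient of a torsion--free hyperbolic group by a normal subgroup with property (T) (\cite{OW}, \cite[Corollary 1.2]{BO}).
\item[(b)]
Every finitely presented group is the quotient of a torsion--free, residually finite, hyperbolic group by a finitely generated normal subgroup (\cite{Wi}; see also \cite{HW}).
\item[(c)]
If $\Gamma$ is finitely presented, $K$ is a finitely generated normal subgroup and $\Gamma/K$ is of type $F_3$, then the fiber product $\Gamma\times_{\Gamma/K}\Gamma\cong K\rtimes\Gamma$ is finitely presented \cite{BBMS}.
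\item[(d)]
If $P$ is finitely generated, residually finite and has infinitely many ends, then $\Out(P)$ is residually finite \cite{MO}.
\item[(e)]
A group is finitely presented if it acts on a simply connected complex with finitely many orbits of cells, finitely presented vertex stabilizers and finitely generated edge stabilizers \cite{Br}.
\end{enumerate}
Now let $P=K*F_n$, where $K$ is finitely generated, freely indecomposable and not cyclic. Every automorphism of $P$ takes $K$ to a conjugate, and $K$ is its own normalizer. So there is a natural surjection $\theta:\Out(P)\to\Out(K)$.
\begin{enumerate}
\item[(f)]
The group $\Out(P)$ is generated by the images of $\Aut(K)$ and $E_n$ \cite{FR}.
\item[(g)]
The group $\Out(P)$ acts on a contractible simplicial complex, the spine of outer space, with finitely many orbits of simplices. The vertices are $P$--trees, each of which admits finitely many collapses, and the simplices are chains of collapses. Each vertex stabilizer has a finite index subgroup of the form $K^j\rtimes\Aut(K)$, with the diagonal action, on which $\theta$ is the obvious map to $\Out(K)$ \cite[Sections 4 and 5]{GL}.
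\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:rips}]
Property (T) is preserved by extensions. By (a), we may therefore assume that $G$ is hyperbolic, and in particular of type $F_3$. We may also assume that $G$ is not residually finite, since otherwise there is nothing to prove. Write $G=\Gamma_1/K_1$ as in (b). Then $\Gamma_1$ is non--elementary and $K_1\neq 1$, so $K_1$ has trivial centralizer in $\Gamma_1$. Set \[\Gamma=\Gamma_1\times F_2,\qquad K=K_1\times F_2.\] The group $K$ is finitely generated, residually finite, freely indecomposable and not cyclic, and it has trivial centralizer in $\Gamma$. Conjugation thus identifies $\Gamma$ with a subgroup of $\Aut(K)$, and $G=\Gamma/K$ with a subgroup of $\Out(K)$.

Choose $n$ as in Lemma \ref{l:T}, let $P=K*F_n$, and define \[\widetilde G=\theta^{-1}(G)<\Out(P).\] This group surjects onto $G$ with kernel $\ker\theta$. A free product of residually finite groups is residually finite, so $\widetilde G$ is residually finite by (d).

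We check that $\ker\theta$ has property (T). The group $\Aut(K)$ normalizes $E_n$, so by (f) each element of $\Out(P)$ is represented by a product $\eta\alpha$ with $\eta\in E_n$ and $\alpha\in\Aut(K)$. This element lies in $\ker\theta$ if and only if $\alpha$ is conjugation by some $k\in K$. In that case $\alpha$ differs by an inner automorphism of $P$ from the automorphism which fixes $K$ and sends each $x_i$ to $k^{-1}x_ik$, and the latter lies in $E_n$. So $\ker\theta$ is the image of $E_n$, and Lemma \ref{l:T} applies.

It remains to show that $\widetilde G$ is finitely presented. Consider its action on the complex in (g). Each vertex stabilizer in $\Out(P)$ surjects onto $\Out(K)$, so $\ker\theta$ has the same orbits of vertices as $\Out(P)$. Since each tree has finitely many collapses, $\widetilde G$ has finitely many orbits of simplices, and each edge stabilizer has finite index in a vertex stabilizer. The vertex stabilizers in $\widetilde G$ are virtually of the form $K^j\rtimes\Gamma$. Such a group is obtained from the amalgam of $j$ copies of $K\rtimes\Gamma$ over $\Gamma$ by making the generators of different copies of $K$ commute. By (c), it is finitely presented. The theorem now follows from (e).
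\end{proof}

We can now prove the characterization of property ($\tau$):

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $Q$ has property ($\tau$). Carry out the construction of Section \ref{s:code} with $\delta=1/2$ and $A=\cO$. By Lemma \ref{l:betti} and Proposition \ref{p:notlarge}, the group $G=N\rtimes Q$ has all the properties in (2), except perhaps residual finiteness. Let $\widetilde G\to G$ be given by Theorem \ref{t:rips}, or by (a) if a torsion--free hyperbolic group is wanted, and let $E$ be the kernel. Taking preimages in $\widetilde G$ preserves indices and does not decrease $b_1$.

Let $H<\widetilde G$ have finite index, and let $\pi:H\to F_2$ be a homomorphism. The group $H\cap E$ has property (T), so its image is a free group with finite abelianization and is trivial. Thus $\pi$ factors through a finite index subgroup of $G$ and cannot be surjective. So $\widetilde G$ is not large, and (1) implies (2). Since $Q$ has an exhausting tower, (2) implies (3). Finally, (3) implies (1) by Proposition \ref{p:notau}.
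\end{proof}

\section{Applications of Theorem \ref{t:main}}
We now prove the remaining statements from the introduction.

\subsection{Nilpotent covers and Alexander varieties}
\begin{proof}[Proof of Corollary \ref{c:nilp}]
Let $Q_n$ be the kernel of $\SL_3(\bZ)\to\SL_3(\bZ/p^n\bZ)$, and let $Q=Q_1$. Then $Q$ is infinite, finitely presented and residually finite, it has property (T), and each $Q/Q_n$ is a finite $p$--group. Take $G$ and $\phi$ from part (2) of Theorem \ref{t:main}, and set $G_n=\phi^{-1}(Q_n)$.
\end{proof}

Let $X$ be a finite complex with this fundamental group. By the main theorem of \cite{Ko}, the Alexander variety of every finite cover $Y\to X$ contains only finitely many torsion points, and $b_1$ is bounded over the finite abelian covers of $Y$. Nevertheless $b_1$ grows linearly in a tower of regular $p$--covers of $X$, and hence so does the dimension of first homology over every field.

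\subsection{$L^2$--Betti numbers}
\begin{proof}[Proof of Corollary \ref{c:l2}]
Suppose that $G$ has an exhausting tower with linear growth. Then some finite index subgroup of $G$ has infinite abelianization, so $G$ does not have property ($\tau$). Apply Proposition \ref{p:notau} to the identity map of $G$. The two statements of the corollary are equivalent by Theorem \ref{t:luck}.
\end{proof}

\subsection{Combinatorial group theory}
The groups of Section \ref{s:code} have many generators. To prove Theorem \ref{t:sharp}, we pass to a finite extension which has only $d$.

\begin{proof}[Proof of Theorem \ref{t:sharp}, part (1)]
Let $Q=\SL_3(\bZ)$. This group is perfect. It is generated by a cyclic permutation matrix $z_0$ of order three and an elementary matrix $y_0$, since the conjugates of $y_0$ by powers of $z_0$ and their commutators give all six elementary generators. Fix $\delta>0$, choose $\Delta$, $r$ and $\cO$ as in Section \ref{s:code}, and let $k=\Delta\rk\cO$.

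Choose distinct primes $\ell_1,\ell_2>3$ congruent to $1$ modulo $k$, and let $m=\ell_1\ell_2$. Let $\nu$ be an integer whose multiplicative order is exactly $k$ modulo each of the two primes. Let $\zeta$ be a primitive $m^{th}$ root of unity, and write $W=\bZ[\zeta]$. Let $c$ be multiplication by $\zeta$ on $W$, and let $\sigma$ be the ring automorphism $\zeta\mapsto\zeta^\nu$. These generate a metabelian group $C$ of order $mk$, in which $\sigma c\sigma^{-1}=c^\nu$.

The $\bZ[C]$--module $W^k$ is generated by $w=(1,\zeta,\ldots,\zeta^{k-1})$. Indeed, the submodule generated by $w$ is a $W$--submodule which contains $w,\sigma w,\ldots,\sigma^{k-1}w$. These vectors are the rows of a Vandermonde matrix with nodes $\zeta^{\nu^i}$, and this matrix is invertible over $W$ by Section \ref{s:units}.

Now construct $N$ using the $\cO$--module \[A=(W\otimes_\bZ\cO)^{d-1}.\] The group $C$ acts $\cO$--linearly on $A$ through $W$. It therefore acts on $N$ by $\gamma(a_e)=(\gamma a)_e$, and this action commutes with that of $Q$. Set \[G=N\rtimes(Q\times C).\] Since $N\rtimes Q$ has finite index in $G$, the group $G$ is finitely presented and not large.

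We claim that $G$ has $d$ generators. Let $v$ be the vertex $(1,0)$ of $\Sigma$. As a $\bZ[C]$--module, the abelian group $A_v$ is a quotient of $A^\Delta\cong(W^k)^{d-1}$, so it has generators $\mu_1,\ldots,\mu_{d-1}$. Let $H<G$ be generated by the $d$ elements \[z_0c,\qquad x=\mu_1y_0\sigma,\qquad\mu_2,\ \ldots,\ \mu_{d-1}.\] The commuting elements $z_0$ and $c$ have coprime orders, so both lie in $H$. In particular, $H\cap A_v$ is a $W$--submodule of $A_v$. It contains \[xcx^{-1}c^{-\nu}=\mu_1\,c^\nu\mu_1^{-1}c^{-\nu},\] which is $(1-\zeta^\nu)\mu_1$ in additive notation. As $1-\zeta^\nu$ is a unit, we get $\mu_1\in H$, and then $y_0\sigma\in H$. So $H\cap(Q\times C)$ projects onto both factors. Its second derived subgroup lies in $Q$ and projects onto $Q$, because $C$ is metabelian and $Q$ is perfect. Hence $H$ contains $Q\times C$, and so also $A_v$. The $Q$--conjugates of $A_v$ generate $N$, and the claim follows.

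Let $\{Q_n\}$ be any tower in $Q$, and set $G_n=N\rtimes Q_n$. These subgroups are normal in $G$, of index $mk[Q:Q_n]$. We have $\Delta\rk A=(d-1)k\rk W$, so Lemma \ref{l:betti} gives \[\frac{b_1(G_n)}{[G:G_n]}\geq(d-1)(1-\delta)\Big(1-\frac1{\ell_1}\Big)\Big(1-\frac1{\ell_2}\Big).\] This is at least $d-1-\eps$ if we first choose $\delta$ small and then choose the primes large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}, part (2)]
Take a finite presentation of $G$ on $d$ generators, with relators of total length $L$. Let $Y$ be the cover of the presentation complex corresponding to a subgroup $H$ of index $n$, and choose a maximal tree in $Y$. There are $m=(d-1)n+1$ edges outside the tree. Among the cochains which vanish on the tree, the cocycles form a subspace of codimension $t=m-b_1(H)$, and this subspace maps isomorphically to $H^1(Y,\bR)$. So any $t+1$ edges outside the tree support a nonzero integral cocycle.

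Suppose that $m\geq(L^2+2)(t+1)$, and choose one such set of $t+1$ edges. At most $(L^2+1)(t+1)$ edges belong to it or share a $2$--cell with one of its members, so we can choose a second such set which avoids all of these. The two resulting cocycles satisfy the hypotheses of Lemma \ref{l:two}, and $G$ is large. This is a contradiction. Hence $t+1>m/(L^2+2)$, and \[b_1(H)=m-t\leq\Big(1-\frac{1}{L^2+2}\Big)(d-1)\,n+2.\qedhere\]
\end{proof}

\end{document}
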